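\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}

\title{Hypersurfaces, multisections and torsion cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how large the dimension of a smooth complex hypersurface $X$ of degree $d$ must be to guarantee that $\CH_k(X)=\ZZ$. With rational coefficients a bound polynomial in $k$ is known, and a linear one is conjectured. We show that for $d\ge 5$ the optimal integral bound is exponential in $k$, with a base asymptotic to $d$. For quintics we find it up to a bounded factor: it is $4^k$. For every prime $p$ we find the $p$-local bound, again up to a bounded factor, in infinitely many degrees.

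For fixed $k$ we also construct smooth hypersurfaces of dimension $(1-o(1))d^k$ with a non-zero Griffiths group of $k$-cycles.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the range in which the integral Chow groups of a hypersurface agree with those of projective space.

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\ge 3$. The Bloch--Beilinson conjectures predict that $\CH_k(X)\otimes\QQ=\QQ$ as soon as $n+1\ge d(k+1)$, see \cite{Pa}. Esnault, Levine and Viehweg \cite{ELV} proved this for $n+1\ge\binom{k+d}{k+1}$, which for fixed $d$ is a polynomial in $k$. With integer coefficients one has $\CH_k(X)=\ZZ$ when $n$ is large enough, see \cite{Pa} and Section V.4 in \cite{Ko}. More precise results are due to Roitman \cite{Ro} for $k=0$, to Tian and Zong \cite{TZ} for $k=1$, and to Pan \cite{Pan} for $k=2$.

We ask for the optimal integral bound. Let $\CH_k(X)_0$ be the kernel of $\deg\colon\CH_k(X)\to\ZZ$. Denote by $N(d,k)$ the largest dimension of a smooth hypersurface $X$ of degree $d$ with $\CH_k(X)_0\ne0$. For a prime $p$ define $N_p(d,k)$ in the same way by the condition $\CH_k(X)_0\otimes\ZZ_{(p)}\ne0$. Our main result is a lower bound.

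\begin{theorem}\label{thm:lower}
Let $p$ be a prime, let $q=p^s$ with $s\ge2$, and let $d>q$. For every sufficiently large $k$ there is a smooth hypersurface $X$ of degree $d$ and dimension $n\ge q^{k-2}$ with a torsion class in $\CH_k(X)$ which is not divisible by $p$. In particular, both $\CH_k(X)$ and the Griffiths group $\Griff_k(X)$ contain an element of order $p$.
\end{theorem}

To state the upper bound, put $\delta(d,p)=p\lfloor d/p\rfloor$ if $p<d$, and $\delta(d,p)=2$ if $p\ge d$.

\begin{theorem}\label{thm:upper}
For every $d\ge3$ there is a constant $C(d)$ such that the following holds for all $k$, all primes $p$ and all hypersurfaces $X\subset\PP^{n+1}$ of degree $d$.

(1) If $n>2d^{k+1}+2k$, then $\deg\colon\CH_k(X)\to\ZZ$ is an isomorphism.

(2) If $n\ge C(d)\,\delta(d,p)^k$, then this map becomes an isomorphism after tensoring with $\ZZ_{(p)}$.
\end{theorem}

The two bounds meet in infinitely many degrees.

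\begin{corollary}\label{cor}
(1) For all large $k$ one has
$$4^{k-2}\le N(5,k)\le C(5)\,4^k .$$

(2) If $q=p^s$ with $s\ge2$ and $q<d<q+p$, then for all large $k$
$$q^{k-2}\le N_p(d,k)\le C(d)\,q^k .$$

(3) For $d\ge5$ all limit points of the sequence $N(d,k)^{1/k}$ lie in $[q(d),d]$, where $q(d)$ is the largest number $p^s<d$ with $p$ prime and $s\ge2$. Moreover $q(d)/d\to1$ as $d\to\infty$.
\end{corollary}

The same method applies when the dimension of the cycles is fixed.

\begin{theorem}\label{thm:fixedk}
Fix $k\ge2$ and $\varepsilon>0$. For every sufficiently large $d$ there is a smooth hypersurface $X$ of degree $d$ and dimension $n\ge(1-\varepsilon)d^k$ with $\Griff_k(X)\ne0$.
\end{theorem}

For $k=2$ these are Fano hypersurfaces of dimension about $d^2$. In contrast, one-cycles on a Fano hypersurface of index at least two are generated by lines \cite{TZ}.

To prove the lower bounds we degenerate an affine part of $X$ to a bundle of cones over $\Aff^k$. The degree of a multisection of this bundle, taken modulo $p$, is invariant under rational equivalence, and the section of vertices lifts to $X$.

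Several ingredients come from earlier work. Divisibility of degrees of multisections is used to detect torsion in the appendix by Gross to \cite{AMG}, and in \cite{IKP}. Our cones are given by a variant of the Fermat--Pfister forms of Schreieder \cite{Sch}. Hotchkiss \cite{Ho} showed that quadric bundles over bases of arbitrarily large dimension obstruct stable rationality already in degree five. The idea of placing the base in the hypersurface by a Segre embedding, and giving different weights to the normal directions, is taken from B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}. Degenerations are used in \cite{RC} to detect a non-zero class in the Griffiths group of a rationally connected variety.

The new points here are the use of forms with two different exponents, and the identity of Lemma \ref{lem:long}. This identity produces a $q$-th power of a non-linear equation from a form of degree only $q+1$, and this is what makes the bound sharp. The proof of Theorem \ref{thm:upper} follows the classical method of moving linear subspaces (\cite{Ro}, \cite{Pa}, \cite{ELV}); we only need to keep track of the prime $p$.

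The paper is organized as follows. Section \ref{sec:criterion} gives a criterion for non-divisibility of a cycle. Theorems \ref{thm:lower} and \ref{thm:fixedk} are proved in Sections \ref{sec:degree} and \ref{sec:fixedk}. Section \ref{sec:upper} contains the upper bound. In Section \ref{sec:compare} we compare the bounds and list what remains open.

\medskip

Varieties are defined over $\CC$ unless another field is named. The Griffiths group is the group of homologically trivial cycles modulo algebraic equivalence. For $m=(m_1,\ldots,m_r)$ we write $z^m=z_1^{m_1}\cdots z_r^{m_r}$, and $e_1,\ldots,e_r$ is the standard basis of $\ZZ^r$.

\section{Diagonal forms and degrees of multisections}\label{sec:criterion}

\subsection{Separated forms}
Fix a prime $p$ and put $K=\CC(t_1,\ldots,t_k)$.

\begin{definition}
Let $\alpha_1,\ldots,\alpha_c\in\ZZ_{\ge0}^k$, and let $n_1,\ldots,n_c\ge p$ be powers of $p$. We call the polynomial
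$$\Phi=\sum_{i=1}^c t^{\alpha_i}Y_i^{n_i}$$
a \emph{separated form} if $\alpha_i-\alpha_j\notin\min(n_i,n_j)\,\ZZ^k$ for all $i\ne j$.
\end{definition}

\begin{lemma}\label{lem:anis}
Let $\Phi$ be separated, and let $K'/K$ be a finite extension of degree prime to $p$. Then $\Phi$ has no non-trivial zero over $K'((\pi))$.
\end{lemma}

\begin{proof}
The field $\widehat K=\CC((t_1))\ldots((t_k))$ has a henselian valuation with residue field $\CC$ and value group $\ZZ^k$, for which $t^\alpha$ has value $\alpha$. The algebra $K'\otimes_K\widehat K$ is a product of fields, and one of them, say $\widehat K'$, has degree prime to $p$ over $\widehat K$. Let $\Gamma$ be its value group. The residue field is algebraically closed of characteristic zero, so $(\Gamma:\ZZ^k)=[\widehat K':\widehat K]$ is prime to $p$.

The field $\widehat K'((\pi))$ contains $K'((\pi))$ and has a composite valuation with value group $\ZZ\times\Gamma$. At a non-trivial zero of $\Phi$, two non-zero terms $t^{\alpha_i}Y_i^{n_i}$ and $t^{\alpha_j}Y_j^{n_j}$ with $i\ne j$ have the same value. The number $\nu=\min(n_i,n_j)$ divides both exponents, so $\alpha_i-\alpha_j\in\nu\Gamma\cap\ZZ^k$. This intersection equals $\nu\ZZ^k$, because $\nu$ is a power of $p$. We get a contradiction.
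\end{proof}

Consider the bundle of cones
$$U=\{\Phi=0\}\subset\Aff^k\times\Aff^c$$
over $\Aff^k$. For a $k$-dimensional subvariety $Z\subset U$ let $\deg(Z/\Aff^k)$ be the degree of the projection $Z\to\Aff^k$. It is zero if the projection is not dominant.

\begin{lemma}\label{lem:degree}
If $\Phi$ is separated, then $Z\mapsto\deg(Z/\Aff^k)$ induces a homomorphism $\CH_k(U)\to\ZZ/p$. It takes the value $1$ on the section $\{Y=0\}$.
\end{lemma}

\begin{proof}
Let $f$ be a non-zero rational function on a subvariety $W\subset U$ of dimension $k+1$. If $W$ does not dominate $\Aff^k$, then no component of $\operatorname{div}(f)$ does. Otherwise the generic fiber of $W$ is a curve over $K$, and the degree of $\operatorname{div}(f)$ over $\Aff^k$ is
$$\sum_P\operatorname{ord}_P(f)\,[K(P):K],$$
where $P$ runs over the closed points of the normalization of this curve. Not all $Y_i$ vanish on $W$, so $\Phi$ has a non-trivial zero in $\CC(W)$, and hence in each completion $K(P)((\pi))$. By Lemma \ref{lem:anis} every degree $[K(P):K]$ is divisible by $p$.
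\end{proof}

\subsection{A criterion for non-divisibility}

\begin{proposition}\label{prop:criterion}
Let $X=\{F=0\}\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$ over $\CC((\tau))$, where $n>2k$. Let $w_0$ be one of the homogeneous coordinates. Suppose that

(i) $X$ contains a $k$-plane $M\subset\{w_0=0\}$;

(ii) the affine space $\{w_0=1\}$ has polynomial coordinates $t_1,\ldots,t_k$, $Y_1,\ldots,Y_c$ over $\CC((\tau))$ in which $F$ has coefficients in $\CC[[\tau]]$, vanishes for $Y=0$, and reduces modulo $\tau$ to a separated form $\Phi$.

Then there is a smooth complex hypersurface of degree $d$ and dimension $n$ with a class $\zeta\in\CH_k$ of degree zero which is not divisible by $p$. The class $\zeta$ is homologically trivial, and it is not divisible by $p$ even modulo algebraic equivalence.
\end{proposition}

\begin{proof}
Let $\Omega=\bigcup_e\CC((\tau^{1/e}))$ be the algebraic closure of $\CC((\tau))$. In the coordinates $(t,Y)$ the equation $F=0$ defines a flat affine scheme $\mathcal U$ over $\CC[[\tau]]$. Its generic fiber is $X\cap\{w_0\ne0\}$ and its special fiber is $U=\{\Phi=0\}$. The specialization map of \S20.3 in \cite{Fu} sends a subvariety to the special fiber of its closure. It does not require properness, and it is compatible with the base changes to $\CC[[\tau^{1/e}]]$. Together with Lemma \ref{lem:degree} it gives a homomorphism
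$$\varphi\colon\CH_k(X_\Omega)\to\CH_k(\mathcal U_\Omega)\to\CH_k(U)\to\ZZ/p .$$

Let $Z\subset X$ be the closure of $\{Y=0\}$. Then $\varphi([Z])=1$. On the other hand $\varphi([M])=0$, since $M$ does not meet the affine chart. So the class
$$\zeta=[Z]-\deg(Z)\,[M]$$
has degree zero and $\varphi(\zeta)=1$. Algebraically trivial classes over an algebraically closed field form a divisible group, so $\varphi$ vanishes on them.

The field $\Omega$ is abstractly isomorphic to $\CC$. Such an isomorphism turns $X_\Omega$ into a complex hypersurface, and it preserves degrees, rational equivalence and algebraic equivalence. Since $2k<n$, a $k$-cycle of degree zero is homologically trivial by the Lefschetz hyperplane theorem.
\end{proof}

\subsection{Segre--Veronese coordinates}\label{sub:coordinates}
Both of our constructions use the following setting. Fix positive integers $a$, $r$ and $q$. Order the set
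$$B=\{0,1,\ldots,a\}^r$$
lexicographically, the first entry being the most significant. Put $B_0=\{0,e_1,\ldots,e_r\}$. The homogeneous coordinates of $\PP^{n+1}$ are divided into three groups:
$$w_m\ \ (m\in B),\qquad g\ge0\ \text{auxiliary coordinates},\qquad u_1,\ldots,u_h .$$

The monomials $w_m=z^m$ define the Segre--Veronese embedding of $(\PP^1)^r$, whose image is cut out by quadrics. Let $Z'\subset\PP^{n+1}$ be given by these quadrics and by $u_1=\ldots=u_h=0$. Then $\dim Z'=r+g$. Let $M$ be the $k$-plane on which all coordinates except $u_1,\ldots,u_{k+1}$ vanish.

\begin{lemma}\label{lem:smooth}
Suppose that $h\ge2k+2$ and $h>r+g$. For every form $F$ of degree $d\ge2$ over $\CC((\tau))$ there is a complex form $G$ of degree $d$, vanishing on $Z'\cup M$, such that $F+G$ defines a smooth hypersurface.
\end{lemma}

\begin{proof}
The linear system of forms of degree $d$ vanishing on $Z'\cup M$ contains

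(a) the forms $u_jT^{d-1}$, where $T$ is any coordinate other than $u_1,\ldots,u_h$;

(b) all multiples of $u_j$ for $j>k+1$;

(c) all multiples of the Segre--Veronese quadrics.

Hence its base locus is $Z'\cup M$. By (a), being singular at a given point of $Z'$ imposes at least $h>\dim Z'$ linear conditions on the system. By (b), being singular at a given point of $M$ imposes at least $h-k-1>\dim M$ conditions. Together with Bertini's theorem this shows that a general member $G_0$ is smooth. So only finitely many of the forms $F+\lambda G_0$ are singular, and we take $G=\lambda G_0$ for a suitable $\lambda\in\CC$.
\end{proof}

For $m\in B\setminus B_0$ put $b_m=(q+1)^{1+\#\{m'\in B\,:\,m'>m\}}$. Then
\begin{equation}\label{eq:weights}
b_m>q,\qquad b_{m'}>q\,b_m\ \text{ for }\ m'<m .
\end{equation}
On the chart $w_0=1$ we replace the $w_m$ by new coordinates $z_i$, $\eta_m$:
\begin{equation}\label{eq:subst}
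w_{e_i}=z_i,\qquad w_m=z^m+\tau^{b_m}\eta_m\quad(m\in B\setminus B_0).
\end{equation}
For each $m\in B\setminus B_0$ choose an index $i$ with $m_i>0$ and put
$$D_m=w_0w_m-w_{e_i}w_{m-e_i}.$$
Since $m-e_i<m$, it follows from (\ref{eq:weights}) that in the new coordinates
\begin{equation}\label{eq:D}
D_m\equiv\tau^{b_m}\eta_m\pmod{\tau^{b_m+1}}.
\end{equation}
For a form $P$ of degree at most $d$ we write $\overline P=w_0^{\,d-\deg P}P$.

\section{Hypersurfaces of fixed degree with a non-zero $p$-torsion in $\CH_k$}\label{sec:degree}

In this section $q=p^s$ with $s\ge2$, and $d>q$. We use the setting of \ref{sub:coordinates} with
$$a=q-1,\qquad r=k-2 .$$

\subsection{Long and short indices}
We call $m\in B\setminus B_0$ \emph{long} if it has more than $q$ non-zero entries, and \emph{short} otherwise. Let $S$ be the set of short indices. Each of them is a sum of $q$ vectors $c\,e_i$ with $0\le c<q$, so $|S|\le(rq)^q$. Thus for large $k$ almost all of the $q^r$ indices are long.

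Let $m$ be long. Denote by $I(m)$ the set of positions of its last $q$ non-zero entries. Write $m=(m^{(1)},m^{(2)})$, where $m^{(2)}$ starts at the first position of $I(m)$. The vector $m^{(1)}$ is non-zero, so it has an immediate predecessor $m^{(1)}_-$ among vectors of the same length with entries in $\{0,\ldots,q-1\}$. Put
$$\mu(m)=\bigl(m^{(1)}_-,\ (q-1,\ldots,q-1)-m^{(2)}\bigr)\in B .$$
For $J\subset I(m)$ put $e_J=\sum_{i\in J}e_i$, and consider the form of degree $q+1$
$$P_m=\sum_{J\subset I(m)}(-1)^{|J|}\,w_{\mu(m)+e_J}\;w_m^{\,q-|J|}\prod_{i\in J}w_{m-e_i}.$$

\begin{lemma}\label{lem:long}
(1) The map $\mu$ is injective on the set of long indices.

(2) The indices $\mu(m)+e_J$ and $m-e_i$ occurring in $P_m$ belong to $B$ and are smaller than $m$.

(3) If $w_{m'}=z^{m'}$ for all $m'<m$, then
$$P_m=z^{\mu(m)}\,(w_m-z^m)^q .$$
\end{lemma}

\begin{proof}
The set $I(m)$ consists of the last $q$ positions at which $\mu(m)$ differs from $q-1$. So $\mu(m)$ determines the place where $m$ was cut, and then both parts of $m$. This proves (1).

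For $i\in I(m)$ we have $m_i\ge1$ and $\mu(m)_i\le q-2$, so the indices belong to $B$. Clearly $m-e_i<m$. The vector $\mu(m)+e_J$ starts with $m^{(1)}_-$, so it is also smaller than $m$. This proves (2).

By (2), under the assumption of (3) the term of $P_m$ indexed by $J$ equals $z^{\mu(m)}(-z^m)^{|J|}w_m^{\,q-|J|}$. It remains to apply the binomial formula.
\end{proof}

Under the substitution (\ref{eq:subst}) each $w_{m'}$ with $m'<m$ is congruent to $z^{m'}$ modulo $\tau^{qb_m+1}$, by (\ref{eq:weights}). Therefore
\begin{equation}\label{eq:P}
P_m\equiv\tau^{qb_m}z^{\mu(m)}\eta_m^q\pmod{\tau^{qb_m+1}}.
\end{equation}

\subsection{The hypersurface}
The short indices will enter with exponent $p$ instead of $q$. To keep their coefficients apart from those in (\ref{eq:P}) we use two more base variables $x$ and $y$.

Put $h=|S|+2k+2$, and take $k$ so large that $h\le p^r$. Choose vectors
$$\beta(m)\in\{0,\ldots,p-1\}^r\ \ (m\in S),\qquad\gamma(j)\in\{0,\ldots,p-1\}^r\ \ (1\le j\le h)$$
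such that $\beta$ and $\gamma$ are both injective. As auxiliary coordinates we take $x$, $y$ and $v_m$ for $m\in S$. So $g=|S|+2$ and
$$n=q^{k-2}+|S|+h .$$
For $m\in S$ put
$$R_m=y\sum_{i=0}^p\binom pi(-x)^i\,v_m^{\,p-i}\,w_{(i+1)\beta(m)}.$$
This makes sense, because the entries of $(i+1)\beta(m)$ are at most $p^2-1\le q-1$. If $w_{m'}=z^{m'}$ for all $m'$, then
\begin{equation}\label{eq:R}
R_m=y\,z^{\beta(m)}\bigl(v_m-xz^{\beta(m)}\bigr)^p .
\end{equation}

The forms $P_m$, $v_mD_m^p$, $R_m$ and $xy\,w_{\gamma(j)}u_j^p$ have degrees $q+1$, $2p+1$, $p+2$ and $p+3$. Since $q\ge p^2$, all these degrees are at most $q+1\le d$. So we can define a form of degree $d$ by
\begin{multline*}
F=\sum_{m\ \mathrm{long}}\tau^{-qb_m}\overline{P_m}
+\sum_{m\in S}\tau^{-pb_m}\overline{v_mD_m^p}\\
+\tau^{-p}\sum_{m\in S}\overline{R_m}
+\tau^{-p}\sum_{j=1}^h\overline{xy\,w_{\gamma(j)}u_j^p}.
\end{multline*}
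We have $h\ge2k+2$ and $h>k+|S|=r+g$. Let $G$ be the form given by Lemma \ref{lem:smooth}.

\begin{proposition}\label{prop:main}
The smooth hypersurface $\{F+G=0\}$ satisfies the assumptions of Proposition \ref{prop:criterion}.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:main}}
Clearly $n>2k$. Every monomial of $F$ contains a variable other than $u_1,\ldots,u_h$, so $F$ vanishes on $M$. So does $G$, and this gives (i).

To check (ii), we complete (\ref{eq:subst}) by the substitution
$$v_m=xz^{\beta(m)}+\tau\xi_m,\qquad u_j=\tau\theta_j .$$
Then $t=(z_1,\ldots,z_r,x,y)$ and $Y=(\eta,\xi,\theta)$ are polynomial coordinates on the chart $w_0=1$ over $\CC((\tau))$. The locus $\{Y=0\}$ is given by
\begin{equation}\label{eq:Z}
w_m=z^m,\qquad v_m=xz^{\beta(m)},\qquad u_j=0 .
\end{equation}
It lies in $Z'$, so $G$ vanishes on it. The form $F$ vanishes on it by Lemma \ref{lem:long} and by (\ref{eq:R}). Modulo $\tau$ our substitution reduces to (\ref{eq:Z}), and $G$ has complex coefficients. Hence $G$ becomes divisible by $\tau$.

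By (\ref{eq:weights}) and (\ref{eq:R}) we have
$$R_m\equiv\tau^p\,y\,z^{\beta(m)}\xi_m^p\pmod{\tau^{p+1}}.$$
Together with (\ref{eq:D}) and (\ref{eq:P}) this shows that $F+G$ has coefficients in $\CC[\tau]$, and that its reduction modulo $\tau$ is
\begin{multline*}
\Phi=\sum_{m\ \mathrm{long}}z^{\mu(m)}\eta_m^q
+\sum_{m\in S}x\,z^{\beta(m)}\eta_m^p\\
+\sum_{m\in S}y\,z^{\beta(m)}\xi_m^p
+\sum_{j=1}^hxy\,z^{\gamma(j)}\theta_j^p .
\end{multline*}

It remains to see that $\Phi$ is separated. The exponents of $(x,y)$ in the four sums are $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$. They are distinct modulo $p$, which settles all pairs of terms from different sums. In the first sum the vectors $\mu(m)$ are distinct modulo $q$ by Lemma \ref{lem:long}. In each of the other sums the exponents of $z$ are distinct modulo $p$ by the choice of $\beta$ and $\gamma$. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
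By Propositions \ref{prop:criterion} and \ref{prop:main}, for large $k$ there is a smooth hypersurface $X$ of degree $d$ and dimension $n\ge q^{k-2}$ with a class $\zeta\in\CH_k(X)_0$ which is not divisible by $p$, even modulo algebraic equivalence. For large $k$ we also have $n\ge4^{k-2}\ge C(d)\,2^k$. Apply Theorem \ref{thm:upper} (2), whose proof does not use the present section, to a prime $p'\ge d$. It gives $\CH_k(X)_0\otimes\ZZ_{(p')}=0$, so $\zeta$ is torsion. (This also follows from \cite{ELV}.) A torsion element which is not divisible by $p$ has order divisible by $p$. This applies to $\zeta$ and to its image in $\Griff_k(X)$. \qed

\section{Cycles of fixed dimension}\label{sec:fixedk}

When $k$ is fixed and $d$ is large there are no long indices. Now most of the normal directions will be the linear ones, $u_j$.

Let $p$ be a prime and $q=p^2$. Choose $a$ with $1\le a\le p-2$, and put $e=\lceil(q-1)/a\rceil$. We use the setting of \ref{sub:coordinates} with $r=k$ and $g=0$. Let $H$ be the set of vectors $\gamma\in\{0,\ldots,q-1\}^k$ which are not congruent modulo $p$ to any element of $B$. We index the coordinates $u$ by $H$, so that
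$$h=|H|=p^k\bigl(p^k-(a+1)^k\bigr).$$

\begin{proposition}\label{prop:fixedk}
If $d\ge q+e$ and $h\ge2k+2$, then there is a smooth hypersurface $X$ of degree $d$ and dimension $(a+1)^k+h-2$ with $\Griff_k(X)\otimes\ZZ/p\ne0$.
\end{proposition}

\begin{proof}
Since $ea\ge q-1$, every $\gamma\in H$ is a sum of $e$ elements of $B$. Let $W_\gamma$ be the product of the corresponding coordinates $w_m$. The forms $w_mD_m^p$ and $W_\gamma u_\gamma^q$ have degrees $2p+1$ and $q+e$, both at most $d$. Put
$$F=\sum_{m\in B\setminus B_0}\tau^{-pb_m}\,\overline{w_mD_m^p}+\tau^{-q}\sum_{\gamma\in H}\overline{W_\gamma u_\gamma^q},$$
and let $G$ be given by Lemma \ref{lem:smooth}. Both forms vanish on $Z'\cup M$.

Make the substitution (\ref{eq:subst}) and $u_\gamma=\tau\theta_\gamma$, and put $t=z$, $Y=(\eta,\theta)$. The locus $\{Y=0\}$ is the affine part of $Z'$. As before, $G$ becomes divisible by $\tau$. By (\ref{eq:D}) the form $F+G$ has coefficients in $\CC[\tau]$ and reduces to
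$$\Phi=\sum_{m\in B\setminus B_0}z^m\eta_m^p+\sum_{\gamma\in H}z^\gamma\theta_\gamma^q .$$
The elements of $B$ are distinct modulo $p$, those of $H$ are distinct modulo $q$, and no element of $H$ is congruent modulo $p$ to an element of $B$. So $\Phi$ is separated, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixedk}]
Let $p$ be the largest prime with $p^2+2p^{3/2}+1\le d$, and let $a=\lfloor\sqrt p\rfloor$. Then $e\le2p^{3/2}+1$, so $d\ge q+e$. By the prime number theorem $p^2/d\to1$ as $d\to\infty$. Also $(a+1)/p\to0$. Hence $h/d^k\to1$, and the theorem follows from Proposition \ref{prop:fixedk}.
\end{proof}

\section{Linear subspaces and the upper bound}\label{sec:upper}

In this section $X=\{F=0\}\subset\PP(V)$ is an arbitrary hypersurface of degree $d$, and $\dim V=n+2$. Projectivizations parametrize lines. For a field $L\supset\CC$ we call a subspace of $V_L=V\otimes L$ \emph{isotropic} if $F$ vanishes on it.

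\subsection{Extending isotropic subspaces}
We use the Tsen--Lang theorem, see Chapter 5 in \cite{Pf}. It says that over a field of transcendence degree $e$ over $\CC$, forms of positive degrees $d_i$ in more than $\sum d_i^{\,e}$ variables have a non-trivial common zero.

\begin{lemma}\label{lem:subspace}
Let $L$ have transcendence degree $e$ over $\CC$. Consider at most $\rho$ forms of degrees between $1$ and $\delta$ on an $L$-vector space $W$. If
$$\dim W>\sigma+\rho\,(\sigma+1)^\delta\,\delta^e,$$
then they all vanish on a subspace of dimension $\sigma+1$.
\end{lemma}

\begin{proof}
Suppose that they vanish on a subspace $W'$ with $\dim W'\le\sigma$, and let $v$ vary in a complement of $W'$. One of our forms vanishes on $W'+Lv$ if $v$ is a zero of at most $(\sigma+1)^\delta$ forms of degrees between $1$ and $\delta$. The Tsen--Lang theorem gives a common solution $v\ne0$, and we conclude by induction.
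\end{proof}

\begin{lemma}\label{lem:extend}
The constant $C(d)$ can be chosen so that either inequality of Theorem \ref{thm:upper} implies the following. Let $0\le j\le k$, let $L$ have transcendence degree $k-j$ over $\CC$, and let $\Lambda,\Lambda'\subset V_L$ be isotropic of dimension $j+1$. Then there are a finite extension $L'/L$ of degree prime to $p$ and a vector $v\in V_{L'}$, not contained in $(\Lambda+\Lambda')_{L'}$, such that $\Lambda_{L'}+L'v$ and $\Lambda'_{L'}+L'v$ are isotropic.
\end{lemma}

\begin{proof}
Expand $F(\lambda+v)$ as a polynomial in $\lambda\in\Lambda$, and do the same for $\Lambda'$. The required condition on $v$ is the vanishing of all coefficients. For each $1\le i\le d$ there are $2\binom{d-i+j}{j}$ coefficients of degree $i$ in $v$, and those of degree $d$ are equal to $F(v)$. Their total number is at most $\rho=2(j+2)^d$. Let $W$ be a complement of $\Lambda+\Lambda'$ in $V_L$, so that $\dim W\ge n-2j$.

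Suppose first that $n>2d^{k+1}+2k$. Since $\binom{d-i+j}{j}\le d^j$, we have
$$\sum_{i=1}^d2\binom{d-i+j}{j}\,i^{\,k-j}\le2d^{k+1}<\dim W .$$
So the Tsen--Lang theorem gives $v\in W$, with $L'=L$.

Now suppose that $n\ge C(d)\delta^k$, where $\delta=\delta(d,p)$. We claim that there is a subspace $W_1\subset V_L$ of dimension $\rho+1$, with $W_1\cap(\Lambda+\Lambda')=0$, on which all our forms of degree divisible by $p$ vanish.

If $p<d$, these forms have degree at most $\delta$. By Lemma \ref{lem:subspace} we find $W_1\subset W$ provided that
$$n>2j+\rho+\rho\,(\rho+1)^d\,\delta^{k-j}.$$
Here $\rho$ is a polynomial in $j$ and $\delta\ge2$. So the right-hand side is less than $C(d)\delta^k$ for a constant depending only on $d$.

If $p\ge d$, the only form to consider is $F$. Put $\sigma=\rho+2j+2$ and apply Lemma \ref{lem:subspace} over $\CC$. It gives an isotropic subspace $W_0\subset V$ of dimension $\sigma+1$ provided that $n+2>\sigma+(\sigma+1)^d$. The right-hand side is a polynomial in $j$, so it is less than $C(d)2^k$ for a suitable $C(d)$. Since $\dim(\Lambda+\Lambda')\le2j+2$, we can choose $W_1$ inside $W_0\otimes L$. The claim is proved.

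There remain at most $\rho$ forms on $\PP(W_1)=\PP^\rho_L$, all of degree prime to $p$. Add linear forms to make their number exactly $\rho$. Their common zero scheme carries a zero-cycle whose degree is the product of their degrees, namely the localized top Chern class of \S14.1 in \cite{Fu}. Hence it has a closed point of degree prime to $p$. This point gives $L'$ and $v$.
\end{proof}

\subsection{Cycles swept out by linear subspaces}
Let $L$ be a finitely generated field of transcendence degree $k-j$ over $\CC$, and let $\Lambda\subset V_L$ be isotropic of dimension $j+1$. Choose a projective model $T$ of $L$ on which $\Lambda$ extends to a subbundle $E\subset V\otimes\cO_T$. Denote by
$$[L,\Lambda]\in\CH_k(X)\otimes\ZZ_{(p)}$$
the push-forward of the fundamental class under $\PP(E)\to X$. It does not depend on $T$, and for a finite extension $L'/L$ we have
\begin{equation}\label{eq:extension}
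[L',\Lambda_{L'}]=[L':L]\cdot[L,\Lambda].
\end{equation}
Let $A_j$ be the $\ZZ_{(p)}$-submodule generated by all these classes with a given $j$, and put $A_{k+1}=0$. Then $A_0=\CH_k(X)\otimes\ZZ_{(p)}$, while $A_k$ is generated by the classes of $k$-planes.

\begin{lemma}\label{lem:neighbors}
If $\Lambda$ and $\Lambda'$ lie in a common isotropic subspace of $V_L$ of dimension $j+2$, then $[L,\Lambda]-[L,\Lambda']\in A_{j+1}$.
\end{lemma}

\begin{proof}
Choose $T$ so that the three subspaces extend to subbundles $E,E'\subset E''$. Let $\pi\colon\PP(E'')\to T$ be the projection. The divisor $\PP(E)\subset\PP(E'')$ is the zero scheme of a section of $\cO(1)\otimes\pi^*(E''/E)$, and similarly for $E'$. So $\PP(E)-\PP(E')$ is linearly equivalent to the pull-back of a divisor on $T$. The push-forward of this pull-back to $X$ lies in $A_{j+1}$. For $j=k$ the variety $T$ is a point and the divisor is zero.
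\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
Part (1) can be checked after localizing at each prime, so we treat both parts together. We claim that
\begin{equation}\label{eq:all}
[L,\Lambda]\equiv[L,\Lambda']\pmod{A_{j+1}}
\end{equation}
for any two isotropic subspaces $\Lambda,\Lambda'\subset V_L$ of dimension $j+1$.

We use descending induction on $\dim(\Lambda\cap\Lambda')$, the case $\Lambda=\Lambda'$ being trivial. By (\ref{eq:extension}) we may replace $L$ by an extension of degree prime to $p$. So we may assume that the vector $v$ of Lemma \ref{lem:extend} is defined over $L$. Choose subspaces $\Lambda_1\subset\Lambda+Lv$ and $\Lambda_1'\subset\Lambda'+Lv$ of dimension $j+1$, both containing $(\Lambda\cap\Lambda')+Lv$. By Lemma \ref{lem:neighbors} we may replace $\Lambda,\Lambda'$ by $\Lambda_1,\Lambda_1'$, which have a larger intersection. This proves (\ref{eq:all}).

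Let $j<k$. Take $\Lambda'=\Lambda_0\otimes L$, where $\Lambda_0\subset V$ is the fiber of $E$ at a closed point of $T$. Then $[L,\Lambda']=0$, because the image of $T\times\PP(\Lambda_0)\to X$ has dimension $j<k$. So $A_j\subset A_{j+1}$, and therefore $A_0=A_k$. For $j=k$ the relation (\ref{eq:all}) says that all $k$-planes in $X$ have the same class. Thus the non-zero module $\CH_k(X)\otimes\ZZ_{(p)}$ is generated by one class of degree $1$. \qed

\section{Comparison of the bounds}\label{sec:compare}

\begin{proof}[Proof of Corollary \ref{cor}]
All lower bounds follow from Theorem \ref{thm:lower}. For the upper bounds we use Theorem \ref{thm:upper} (2), and the fact that an abelian group vanishes if all its localizations do. In (1) we have $\delta(5,2)=4$, $\delta(5,3)=3$ and $\delta(5,p)=2$ for $p\ge5$. In (2) we have $\delta(d,p)=q$. In (3) we have $\delta(d,p)\le d$ for all $p$. Finally, $q(d)$ is at least the square of the largest prime below $\sqrt d$, so $q(d)/d\to1$ by the prime number theorem.
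\end{proof}

Table \ref{tab} lists the resulting bounds in some small degrees.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
$d$ & 5 & 6 & 7 & 8 & 9 & 10 & 11 & 17\\
\hline\hline
$\liminf N(d,k)^{1/k}\ge$ & 4 & 4 & 4 & 4 & 8 & 9 & 9 & 16\\
\hline
$\limsup N(d,k)^{1/k}\le$ & 4 & 6 & 6 & 8 & 9 & 10 & 10 & 16\\
\hline
\end{tabular}
\end{center}
\caption{Rates of growth.}\label{tab}
\end{table}

\begin{remark}
Theorem \ref{thm:lower} does not apply to cubics and quartics, and in most degrees we do not find the exact rate of growth. Our hypersurfaces are also special, since they are chosen to contain a given toric variety. We leave the following questions open.

\medskip

{\bf Question 1.} Let $d>p^2$. Does $N_p(d,k)^{1/k}$ tend to the largest power of $p$ which is smaller than $d$?

\medskip

{\bf Question 2.} For a very general hypersurface of fixed degree, does $\CH_k(X)=\ZZ$ hold once $n$ exceeds a polynomial in $k$?
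\end{remark}

\end{document}
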